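\documentclass[10pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\ta}{\mathfrak{a}}
\newcommand{\mc}{\mathsf{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ut}{\tilde u}
\newcommand{\hh}{\tilde h}
\newcommand{\rt}{\tilde\rho}
\newcommand{\Dt}{\tilde D}
\newcommand{\Uin}{U^{\mathrm{in}}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Local Existence and Uniqueness for a Compressible Liquid with Free Surface without Compatibility Conditions}
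\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the free-boundary compressible Euler equations for a liquid, locally in time, for smooth initial data that satisfy no compatibility condition. The initial pressure on the surface may be positive, zero, or positive on one part and zero on the rest. No smallness, symmetry or irrotationality is assumed. The Taylor coefficient is replaced by an explicit function $\ta$ of the data, which involves the mean curvature. If $\ta>0$, the solution has a smooth free surface, preceded by a rarefaction wave whose strength is allowed to vanish. If $\ta<0$, the liquid cavitates at once and sheds a pressureless layer. In both cases the solution is unique among bounded admissible weak solutions. In particular, we obtain the initial stage of Rayleigh's cavity collapse in a compressible liquid for every strictly mean convex cavity.
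\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider a compressible liquid surrounded by vacuum in $\R^d$, $d\ge2$. At time $t$ it occupies a domain $\Omega_t$, in which its density $\rho$ and velocity $u$ satisfy
\begin{equation}\label{euler}
D_t\rho+\rho\dive u=0,\qquad \rho D_tu+\nabla p(\rho)=0,\qquad D_t:=\p_t+u\cdot\nabla .
\end{equation}
The conditions on the free surface are
\begin{equation}\label{bc}
p=0\ \text{ on }\p\Omega_t,\qquad D_t\text{ is tangent to }\textstyle\bigcup_t\{t\}\times\p\Omega_t .
\end{equation}
We normalize the density at zero pressure to be $1$ and assume
\begin{equation}\label{eos}
p\in C^\infty([1,\infty)),\qquad p(1)=0,\qquad p'>0,\qquad p''\ge0 .
\end{equation}
This includes the Tait law $p=K(\rho^\gamma-1)$, $\gamma\ge1$. Uniform gravity is also covered, since it disappears in a freely falling frame. The initial domain $\Omega=\Omega_0$ has a smooth compact boundary $\Gamma$ with outward unit normal $N$, and
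\begin{equation}\label{data}
(\rho_0,u_0)\in C^\infty(\overline\Omega),\qquad \rho_0>1\ \text{ in }\Omega .
\end{equation}
If $\Omega$ is unbounded, the data are taken to be constant outside a ball.

\paragraph*{Enthalpy and Riemann variable}
Define the sound speed, the enthalpy and the Riemann variable by
\[
c=\sqrt{p'(\rho)},\qquad h=\int_1^\rho\frac{p'(\lambda)}{\lambda}\,d\lambda,\qquad r=\int_1^\rho\frac{\sqrt{p'(\lambda)}}{\lambda}\,d\lambda ,
\]
and denote their initial values by $c_0,h_0,r_0$. We regard $\rho$ and $c$ as functions of $r\in[0,\infty)$ and put $\bar c=c(0)$. Then $dh=c\,dr$ and $c'(r)\ge0$. For $U=(r,u)$, system \eqref{euler} reads $D_tr+c\dive u=0$, $D_tu+c\nabla r=0$, that is,
\begin{equation}\label{sym}
P(U):=\p_tU+\sum_jA_j(U)\p_jU=0,\qquad A(U,\xi):=\sum_j\xi_jA_j(U)=(u\cdot\xi)I+c\begin{pmatrix}0&\xi^T\\ \xi&0\end{pmatrix}.
\end{equation}

\paragraph*{Compatibility conditions and the Taylor sign condition}
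A solution can be smooth up to the corner $\{0\}\times\Gamma$ only if
\begin{equation}\label{comp}
D_t^kr=0\quad\text{on }\{0\}\times\Gamma,\qquad k=0,1,2,\dots,
\end{equation}
where time derivatives are computed from \eqref{sym}. The first two conditions say that $p(\rho_0)$ and $\dive u_0$ vanish on $\Gamma$. The classical theory also assumes the Taylor sign condition
\begin{equation}\label{taylor}
-\p_Nh_0>0\quad\text{on }\Gamma .
\end{equation}
Each condition in \eqref{comp} has infinite codimension, and basic examples violate even the first one. They include the release of a compressed liquid and Rayleigh's problem \cite{Rayleigh,Hunter} of an empty cavity in a liquid at rest under positive pressure. Our purpose is to remove \eqref{comp} altogether and to find the condition that then takes the place of \eqref{taylor}.

\subsection{History and background}

Lindblad \cite{Lindblad} proved local existence for \eqref{euler}--\eqref{bc} under \eqref{comp} and \eqref{taylor}. Trakhinin \cite{Trakhinin} treated non-isentropic and relativistic fluids, Coutand--Hole--Shkoller \cite{CHS} avoided the loss of derivatives, and Ginsberg--Lindblad--Luo \cite{GLL} included self-gravitation. Recently T.~Luo and R.~Zhang \cite{LuoZhang} proved Hadamard well-posedness for velocities in $H^s$, $s>3$, assuming \eqref{comp} for $k<s$. To our knowledge, every existence theorem for this problem without symmetry assumes \eqref{comp} up to some order. For the role of \eqref{taylor} in the incompressible case, see Ebin \cite{Ebin}.

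Incompatible data emit waves from the corner. Multi-dimensional centered rarefaction waves were first constructed by Alinhac \cite{Alinhac}, and sonic waves, across which only derivatives jump, by M\'etivier \cite{Metivier}. Rarefaction waves in the Riemann problem were studied by Chen--Li \cite{ChenLi}, Luo--Yu \cite{LuoYu} and Jia--Luo \cite{JiaLuo1}. Li \cite{Li1,Li2} treated incompatible data on a fixed boundary that produce a shock or a rarefaction wave. For a polytropic gas, Jia--Luo \cite{JiaLuo2} constructed nearly planar fans in two dimensions that extend all the way to vacuum. A liquid behaves differently, because its fan ends at positive density. Between the fan and the vacuum there is a further region, whose free boundary may be Rayleigh--Taylor unstable.

\subsection{The weak formulation}

We assume that the liquid does not sustain tension, and set $p=h=0$ for $0\le\rho\le1$. This is the usual cut-off model of cavitation; Christodoulou's two-phase model \cite{Christodoulou} is a relativistic counterpart. Let $Q(\rho)=\int_0^\rho h(\lambda)\,d\lambda$, so that $Q+p=\rho h$.

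\begin{defn}
An \emph{admissible solution} on $[0,T]$ is a pair $(\rho,u)\in L^\infty((0,T)\times\R^d)$ with $\rho\ge0$ such that
\begin{equation}\label{weak}
\begin{gathered}
\p_t\rho+\dive(\rho u)=0,\qquad \p_t(\rho u)+\dive(\rho u\otimes u)+\nabla p=0,\\
\p_t\big(\tfrac12\rho|u|^2+Q\big)+\dive\big((\tfrac12\rho|u|^2+Q+p)u\big)\le0
\end{gathered}
\end{equation}
hold against test functions in $C_c^\infty([0,T)\times\R^d)$, including the initial terms. The data \eqref{data} are extended by $\rho_0=0$ outside $\Omega$. We call the solution \emph{liquid} if $\rho\in\{0\}\cup[1,\infty)$ almost everywhere.
\end{defn}

A classical solution of \eqref{euler}--\eqref{bc}, extended by zero, is a liquid admissible solution.

\subsection{The main result}

Let $\dive_\Gamma$ be the tangential divergence and $\mc=\dive_\Gamma N$ the mean curvature of $\Gamma$, which is positive if $\Omega$ is a ball. Near $\Gamma$ we write $x=y-zN(y)$ with $y\in\Gamma$, so that $z>0$ in $\Omega$.

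\begin{defn}
Let $\mu(r)=\big(\bar c/(\rho(r)c(r))\big)^{1/2}$. The \emph{effective Taylor coefficient} of the data is the function on $\Gamma$ given by
\begin{equation}\label{adef}
\ta=\mu(r_0)\big(-\p_Nh_0-c_0\dive u_0\big)-\frac12\int_0^{r_0}\mu(r)\Big(\dive_\Gamma u_0+\big(r_0-r+c(r)\big)\mc\Big)\,dr .
\end{equation}
\end{defn}

\begin{thm}[Main theorem]\label{main}
Assume \eqref{eos} and \eqref{data}, and suppose that $\ta$ has no zero on $\Gamma$. Then for some $T>0$ there is an admissible solution on $[0,T]$, and it satisfies \eqref{weak} with equality. Every admissible solution with the same data on an interval $[0,T']\subset[0,T]$ has the same density and momentum.

The fluid is bounded by a graph $z=Z_2(t,y)$ with $Z_2\in C^\infty([0,T]\times\Gamma)$. Near each connected component of $\Gamma$ it has one of the following two forms.
\begin{itemize}
\item[A.] Let $\ta>0$. There are smooth functions $Z_0,Z_1$ that vanish at $t=0$ and satisfy $Z_2<Z_1\le Z_0$ for $t>0$. The solution is continuous on $\{z\ge Z_2\}$ for $t>0$. It is smooth in $(t,x)$ on $\{z\ge Z_0\}$ and on $\{Z_2\le z\le Z_1\}$, and smooth in $(t,z/t,y)$ on $\{Z_1\le z\le Z_0\}$, in each case up to $t=0$. Moreover $\rho>1$ for $z>Z_2$, the conditions \eqref{bc} hold, and the inward normal derivative of $h$ on the free surface is $\ta+O(t)$.
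\item[B.] Let $\ta<0$. For every $t>0$ the whole surface $z=Z_2$ is lined with an open layer in which $0<\rho<1$ and $D_tu=0$ almost everywhere.
\end{itemize}
If $\ta>0$ on all of $\Gamma$, the solution is liquid and solves \eqref{euler}--\eqref{bc}.
\end{thm}

The alternative is local, and so the sign condition is sharp up to the case of equality.

\begin{thm}\label{local}
Assume \eqref{eos} and \eqref{data}, and let $\ta(y_0)\ne0$ at some $y_0\in\Gamma$. Then in a neighborhood of $(0,y_0)$ every admissible solution has the form A or B, according to the sign of $\ta(y_0)$. In particular, a liquid admissible solution can exist only if $\ta\ge0$ on $\Gamma$.
\end{thm}

\begin{cor}\label{ray}
Let $u_0=0$ and let $\rho_0>1$ be constant. If $\Omega$ is the exterior of a bounded, strictly mean convex cavity, then Rayleigh's problem has a unique admissible solution for a short time, and it is liquid with a smooth free surface. If $\Omega$ is bounded, there is no liquid admissible solution.
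\end{cor}

\subsection{Comparison with existing results}

For compatible data $\ta=-\p_Nh_0$, and we recover \eqref{taylor}. If only the condition $k=0$ in \eqref{comp} holds, then $\ta=-\p_Nh_0-\bar c\dive u_0$. Thus, without compatibility, \eqref{taylor} is neither necessary nor sufficient for the existence of a liquid solution. The set $\{y\in\Gamma:\rho_0(y)=1\}$, over which the wave has zero strength, may be any closed set. Hence a single front may be a rarefaction wave in one place and a sonic wave in another. Uniqueness requires no regularity of the competing solution or of its support.

Our data are smooth, and we use Lindblad's theorem for compatible data as an ingredient. We make no claim near the zeros of $\ta$. Part B concerns the cut-off pressure law, and says nothing about liquids that sustain tension.

\paragraph*{List of notations}
\begin{itemize}
\item $n=\nabla z=-N$. Functions on $\Gamma$ are extended to be constant along normals.
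\item $w=u\cdot n$, $v=u-wn$, and $R_\pm=r\pm w$.
\item $u_*=u_0+r_0N$ and $\sigma_*=\bar c-c_0-r_0\le0$, as functions on $\Gamma$.
\item A smooth function is \emph{flat} on a set if it vanishes there with all its derivatives.
\item $f_\pm=\max(\pm f,0)$, except in the symbol $R_\pm$. The time $T$ may decrease finitely many times.
\end{itemize}

\section{Strategy of the proof and auxiliary results}

\subsection{An overview of the proof}

The proof has four parts.
\begin{enumerate}
\item \emph{Uniqueness} (Section \ref{secrel}). We use the relative energy of Dafermos \cite{Dafermos} and DiPerna \cite{DiPerna}, together with the favorable sign of a rarefaction wave, as in \cite{ChenChen,FK}. The enthalpy of the reference solution is continued into the vacuum with \emph{negative} values. This produces a nonlinear analogue of the Taylor boundary term in the linearized energy of \cite{Trakhinin}.
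\item \emph{The fan} (Section \ref{secfan}). We do not construct a wave of vanishing strength directly. We construct a fan that is wider than needed, and cut it afterwards. An ordinary differential equation across the fan gives \eqref{adef}.
\item \emph{The case $\ta>0$} (Section \ref{secplus}). We cut the fan along a characteristic hypersurface $\Sigma_1$. By solving backward in time we find \emph{compatible} data whose solution has the same trace on $\Sigma_1$. Their Taylor coefficient is $\ta$, so the classical theory gives the flow behind $\Sigma_1$.
\item \emph{The case $\ta<0$} (Section \ref{secminus}). Each particle moves freely once its pressure reaches zero. The sign of $\ta$ makes this free motion expansive.
\end{enumerate}
The reduction of a characteristic problem to a Cauchy problem through Borel's lemma is due to Rendall \cite{Rendall}. A related reduction for shocks and vortex sheets behind a fan appears in \cite{JiaLuo1}. The formal expansion of a fan goes back to \cite{Alinhac}, and flat errors are removed by a Fuchsian argument, cf.\ \cite{Kichenassamy}.

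\subsection{Auxiliary results}

We use the classical local theory and the Moser estimates for symmetric hyperbolic systems \cite[Chapter 2]{Majda}, and the following result.

\begin{thm}[{Lindblad \cite[Theorem 1.1]{Lindblad}}]\label{lind}
Let $\overline\Omega$ be diffeomorphic to a closed ball, and let the data \eqref{data} satisfy \eqref{taylor} and all the conditions \eqref{comp}. Then \eqref{euler}--\eqref{bc} has a solution on some interval $[0,T]$ that is smooth up to the boundary.
\end{thm}

For the constructions we extend $c$ to a smooth function on $\R$ that is bounded below by a positive constant and satisfies $c'\ge-\frac12$. Then \eqref{sym} is defined for all $U\in\R^{1+d}$. States with $r<0$ are auxiliary and do not occur in the final solution. Borel's lemma is used in the form $\sum_k\chi(\zeta/\eps_k)\zeta^kf_k/k!$, with a cutoff $\chi$ and rapidly decreasing $\eps_k$. In particular, the sum is flat at $t=0$ if all the $f_k$ are.

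In the rest of this section, and in Sections \ref{secfan}--\ref{secminus}, $\Gamma$ denotes one connected component of $\p\Omega$. Let $Z\in C^\infty([0,T]\times\Gamma)$ vanish at $t=0$, and put $\zeta=z-Z(t,y)$ and $\Sigma=\{\zeta=0\}$. At each time $\Sigma$ divides $\R^d$ into two parts. The one toward which $n$ points is \emph{ahead} of $\Sigma$, and the other is \emph{behind}. In the coordinates $(t,\zeta,y)$,
\[
P(U)=\TT(U)U+B(U)\p_\zeta U,\qquad \TT(U)=\p_t+\sum_iA(U,\nabla y^i)\p_{y^i},\qquad B(U)=-\p_tZ\,I+A(U,\nabla\zeta).
\]
We say that $\Sigma$ is \emph{acoustic} for $U$, or for its trace $G=U|_\Sigma$, if
\begin{equation}\label{eik}
\p_tZ=u\cdot\nabla\zeta+c|\nabla\zeta|\quad\text{on }\Sigma .
\end{equation}
The symmetric matrix $B(G)$ then has the eigenvalues $0$, $-c|\nabla\zeta|$ and $-2c|\nabla\zeta|$. Its kernel is spanned by $e=2^{-1/2}(1,\nabla\zeta/|\nabla\zeta|)$. If moreover $P(U)=0$ on $\Sigma$, the trace satisfies the constraint
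\begin{equation}\label{constraint}
e\cdot\TT(G)G=0 .
\end{equation}

\subsubsection{Energy inequalities}

\begin{lem}\label{energy}
Let $U,U'$ be bounded and smooth, let $W=U'-U$ be square integrable in $x$, and let $\Sigma$ be acoustic for $U$. Put $\ell(t)=\|\nabla U\|_{L^\infty}+\|\nabla U'\|_{L^\infty}$.

(1) Suppose that $P(U')=P(U)$ ahead of $\Sigma$. If $\chi\ge0$ is bounded and Lipschitz with $\p_t\chi+(|u|+c)|\nabla\chi|\le0$, then $E=\int_{\rm ahead}\chi|W|^2$ satisfies $E'\le C\ell E$. Only the values on the support of $\chi$ matter.

(2) Suppose that $P(U')=P(U)$ behind $\Sigma$. Then $E=\int_{\rm behind}|W|^2$ satisfies $E'\ge-C\ell E$.
\end{lem}
\begin{proof}
On the relevant side, $\p_t|W|^2+\sum_j\p_j(W\cdot A_j(U)W)=O(\ell|W|^2)$. The contribution of $\Sigma$ to $E'$ is the integral of $\chi W\cdot BW/|\nabla\zeta|$ in (1), and of $-W\cdot BW/|\nabla\zeta|$ in (2). Since $B\le0$ on $\Sigma$, both claims follow.
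\end{proof}

\subsubsection{Transversal derivatives on an acoustic hypersurface}\label{secjets}

Let $G$ be smooth on $[0,T]\times\Gamma$ and satisfy \eqref{eik} and \eqref{constraint}. For a function $U$ with trace $G$, put $U_{[k]}=\p_\zeta^kU|_\Sigma$. With $B=B(G)$ and $\TT=\TT(G)$, Leibniz's rule gives
\begin{equation}\label{hier}
\p_\zeta^kP(U)|_\Sigma=BU_{[k+1]}+\TT U_{[k]}+\Phi_k .
\end{equation}
Here $\Phi_0=0$, and $\Phi_1$ is a quadratic polynomial in $U_{[1]}$. For $k\ge2$, $\Phi_k$ is the sum of $M_kU_{[k]}$, where $M_k$ is affine in $U_{[1]}$, and a polynomial in $U_{[j]}$, $\p_yU_{[j]}$, $1\le j<k$. All coefficients are smooth on $[0,T]\times\Gamma$.

Write $U_{[k]}=\alpha_ke+U_{[k]}^\perp$ with $U_{[k]}^\perp\perp e$. The matrix $B$ is invertible on $e^\perp$, and the $e$-component of \eqref{hier} for $k=0$ vanishes by \eqref{constraint}. Hence $P(U)$ is flat on $\Sigma$ if and only if
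\begin{equation}\label{hier2}
U_{[k]}^\perp=-B^{-1}\big(\TT U_{[k-1]}+\Phi_{k-1}\big)^\perp,\qquad e\cdot\big(\TT U_{[k]}+\Phi_k\big)=0\qquad\text{for all }k\ge1 .
\end{equation}
The second equation is an ordinary differential equation for $\alpha_k$ along the smooth vector field
\[
X=\p_t+\sum_i\big(e\cdot A(G,\nabla y^i)e\big)\p_{y^i}.
\]
It is of Riccati type for $k=1$ and \emph{linear} for $k\ge2$. Thus only the first step can shorten the time interval.

\subsubsection{Equations with a flat source}

\begin{lem}\label{fuchs}
(1) Let $b,q,f$ be smooth on $[0,T]\times\Gamma$, with $f$ flat at $t=0$. Then $tX\beta+b\beta+q\beta^2=f$ has a smooth solution on some $[0,T']\times\Gamma$ that is flat at $t=0$. If $q=0$, one can take $T'=T$.

(2) Let $U^a$ satisfy $|\p_{t,x}^\alpha U^a|\le C_\alpha t^{-|\alpha|}$ on $(0,T]\times\R^d$ for all $\alpha$, and let $F\in C_c^\infty([0,T]\times\R^d)$ be flat at $t=0$. Then
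\[
P(U^a+W)=P(U^a)-F
\]
has a smooth solution $W$ on some $(0,T']\times\R^d$. All its derivatives are $O(t^j)$ in $L^2\cap L^\infty$ for every $j$.
\end{lem}
\begin{proof}
We begin with (2). Let $W$ be the solution with $W=0$ at $t=\eps$. It satisfies
\[
\p_tW+\sum_jA_j(U^a+W)\p_jW+\sum_j\big(A_j(U^a+W)-A_j(U^a)\big)\p_jU^a=-F .
\]
Put $\|W\|_s^2=\sum_{|\alpha|\le s}t^{2|\alpha|-d}\|\p_x^\alpha W\|_{L^2}^2$, the squared $H^s$ norm of $x\mapsto W(t,tx)$. The functions $x\mapsto U^a(t,tx)$ are bounded in every $C^k$, uniformly in $t$. Rescaling produces a factor $1/t$ in the spatial terms, and so does differentiating the weights. Fix $s_0>d/2+1$. As long as $\|W\|_{s_0}\le1$, the usual energy estimate gives $\frac{d}{dt}\|W\|_s\le C_st^{-1}\|W\|_s+\|F\|_s$ for all $s\ge s_0$. Therefore
\[
\|W(t)\|_s\le\int_0^t(t/\tau)^{C_s}\|F(\tau)\|_s\,d\tau\le C_{s,j}t^j\qquad\text{for every }j,
\]
uniformly in $\eps$. The case $s=s_0$ closes the bootstrap on an interval $[\eps,T']$ with $T'$ independent of $\eps$. Time derivatives are estimated from the equation, and the Arzel\`a--Ascoli theorem gives a limit as $\eps\to0$.

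For (1), use the flow of $X$ to arrange $X=\p_t$. The solution that vanishes at $t=\eps$ satisfies $|\beta|\le\int_0^t(t/\tau)^C|f|\,\tau^{-1}d\tau$ as long as $|\beta|\le1$, and without this restriction if $q=0$. Its $y$-derivatives solve linear equations of the same type, and we conclude as before.
\end{proof}

\section{The relative energy estimate}\label{secrel}

Let $\varrho:[0,\infty)\to[1,\infty)$ be the inverse of $h$. For a vector field $\ut$ write $\Dt=\p_t+\ut\cdot\nabla$.

\begin{defn}\label{refdef}
A triple $(\rt,\ut,\hh)$ of bounded functions on $(0,T)\times\R^d$ is a \emph{reference solution} if the following hold for some constant $C$.
\begin{itemize}
\item[(R1)] $\ut$ and $\hh$ are locally Lipschitz for $t>0$ and belong to $W^{1,1}_{\rm loc}([0,T]\times\R^d)$. The trace $\hh(0)$ is nonzero a.e.
\item[(R2)] $\p_t\rt+\dive(\rt\ut)=0$ for $t>0$. Also $\rt=\varrho(\hh)$ on $\{\hh>0\}$, $0\le\rt\le1$ on $\{\hh=0\}$, and $\rt=0$ on $\{\hh<0\}$.
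\item[(R3)] A.e.\ on $\{\hh>0\}$ we have $\Dt\ut+\nabla\hh=0$, $\ \nabla\ut+\nabla\ut^T\ge-CI$, and $\Dt\hh\le(t^{-1}+C)\hh$.
\item[(R4)] A.e.\ on $\{\hh\le0\}$ we have $|\nabla\ut|\le C$ and $|\Dt\ut+\nabla\hh|^2+|\Dt\hh|+(\dive\ut)_-\le C|\hh|$.
\end{itemize}
\end{defn}

Then $(\rt,\ut)$ is an admissible solution, with equality in \eqref{weak}. Indeed, $p(\rt)$ and $Q(\rt)$ are Lipschitz functions of $\hh$, and almost everywhere $\rt\Dt\ut=-\nabla p(\rt)$ and $\Dt Q+(Q+p)\dive\ut=0$. Together with (R2), this gives \eqref{weak} for $t>0$. By (R1), the data $\rt(0)=\varrho(\hh(0)_+)1_{\{\hh(0)>0\}}$ and $\ut(0)$ are attained in $L^1_{\rm loc}$.

\begin{prop}\label{unique}
Let $(\rho,u)$ be an admissible solution whose initial density and momentum agree with those of a reference solution on the ball $|x-x_0|<R$. Then $(\rho,\rho u)=(\rt,\rt\ut)$ a.e.\ in the cone $|x-x_0|<R-Mt$, for as long as both are defined. The constant $M$ depends only on $p$ and the $L^\infty$ norms of the two solutions.
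\end{prop}

\begin{proof}
\emph{Step 1: The relative energy.} Let $\Pi(\hh)=p(\varrho(\hh_+))$, so that $\Pi'=\varrho$ on $(0,\infty)$. With $h=h(\rho)$, set
\[
\EE=\tfrac12\rho|u-\ut|^2+Q(\rho)-\rho\hh+\Pi(\hh),\qquad
\mathcal F=\EE\ut+\big(\tfrac12\rho|u-\ut|^2+\rho(h-\hh)\big)(u-\ut).
\]
For $\hh>0$ we have $Q(\rho)-\rho\hh+\Pi(\hh)=\int_{\varrho(\hh)}^\rho(h(\lambda)-\hh)\,d\lambda$. For $\hh\le0$ the same expression is $Q(\rho)+\rho|\hh|$. Considering $\rho\ge1$ and $\rho<1$ separately, we find $\gamma_0>0$ such that
\begin{equation}\label{coer}
\EE\ge\tfrac12\rho|u-\ut|^2+\gamma_0(h-\hh_+)^2+(1-\rho)_+\hh_++\rho\hh_- .
\end{equation}
In particular $|\mathcal F|\le M\EE$. Add to the energy inequality the momentum equation multiplied by $-\ut$ and the mass equation multiplied by $\frac12|\ut|^2-\hh$. Using also the chain rule for $\Pi(\hh)$, we obtain $\p_t\EE+\dive\mathcal F\le\mathcal S$, where
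\[
\mathcal S=-\rho(u-\ut)\cdot(\Dt\ut+\nabla\hh)-\rho\nabla\ut:(u-\ut)\otimes(u-\ut)-(\rho-\Pi'(\hh))\Dt\hh-(p(\rho)-\Pi(\hh))\dive\ut .
\]
The value of $\Pi'(0)$ is irrelevant, since $\Dt\hh=0$ a.e.\ on $\{\hh=0\}$. The computation is valid up to $t=0$, because the densities and fluxes in \eqref{weak} are bounded and the multipliers lie in $W^{1,1}_{\rm loc}\cap L^\infty$.

\emph{Step 2: The source term.} On $\{\hh\le0\}$, (R4), \eqref{coer} and $p(\rho)\le C\rho$ give $\mathcal S\le C\EE$. On $\{\hh>0\}$ we have $\Dt\hh=-p'(\rt)\dive\ut$, so the last two terms of $\mathcal S$ add up to $-\pi\dive\ut$, where
\[
\pi=p(\rho)-p(\rt)-p'(\rt)(\rho-\rt),\qquad 0\le\pi\le p'(\rt)(1-\rho)_++C(h-\hh)^2 .
\]
The lower bound holds because the extended $p$ is convex. By (R3), $(\dive\ut)_-$ and $(\Dt\hh)_+$ are bounded. Therefore
\[
\mathcal S\le C\EE+1_{\{\hh>0\}}(1-\rho)_+(\Dt\hh)_+ .
\]

\emph{Step 3: A singular Gronwall argument.} Let $\chi=(R-|x-x_0|-Mt)_+$ and
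\[
E(t)=\int\chi\EE\,dx,\qquad J(t)=\int_{\{\hh>0\}}\chi(1-\rho)_+(\Dt\hh)_+\,dx .
\]
Since $\chi\EE=0$ initially, $E(t)\le I(t):=\int_0^t(CE+J)\,d\tau$ for a.e.\ $t$. In particular $E(t)=O(t)$. For any $\eps>0$, \eqref{coer} gives
\[
J(t)\le C\eps^{-1}E(t)+C\big|\{x:|x-x_0|<R,\ 0<\hh(t,x)<\eps\}\big| .
\]
Let $t\to0$ and then $\eps\to0$. By (R1) we get $J(t)\to0$, and so $I(t)=o(t)$. On the other hand, (R3) and \eqref{coer} give $J\le(t^{-1}+C)E$, and hence $I'\le(t^{-1}+C)I$. The coefficient of $t^{-1}$ is exactly one, as in Nagumo's uniqueness criterion. Thus $t^{-1}e^{-Ct}I(t)$ is nonincreasing and tends to zero as $t\to0$. It follows that $E=0$.

\emph{Step 4: The density.} By \eqref{coer}, in the cone we have $\rho u=\rho\ut$, and $\rho=\rt$ outside $\{\hh=0\}$. Thus $\rho-\rt$ solves the continuity equation with the locally Lipschitz velocity $\ut$, and so does $|\rho-\rt|$. Taking $M\ge\|\ut\|_{L^\infty}$, we see that $\int\chi|\rho-\rt|\,dx$ is nonincreasing for $t>0$. It tends to zero as $t\to0$, because the measure of $\{\hh(t)=0\}$ in the ball does.
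\end{proof}

\begin{lem}\label{extend}
Let $(h,u)$ be a solution of \eqref{euler}--\eqref{bc} that is smooth up to a compact free surface and satisfies \eqref{taylor}. For a short time, any smooth extension $(\hh,\ut)$ across the surface is such that $\hh<0$ on the vacuum side and (R3), (R4) hold, in a neighborhood of the surface. In particular, the solutions of Theorem \ref{lind} extend to reference solutions for a short time.
\end{lem}
\begin{proof}
By \eqref{taylor}, $\hh$ is comparable to the signed distance from the surface. The smooth functions $\Dt\hh$, $\dive\ut$ and $\Dt\ut+\nabla\hh$ vanish on the surface, so they are $O(|\hh|)$. This proves the first claim. Where $|\hh|$ is bounded below and $(\hh,\ut)$ is Lipschitz, the inequalities in (R3) and (R4) are automatic. We may therefore interpolate to $(\hh,\ut)=(-1,0)$ farther out in the vacuum.
\end{proof}

\section{Construction of the rarefaction fan}\label{secfan}

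Extend $(r_0,u_0)$ smoothly to $\R^d$, keeping it constant outside a ball, and let $\Uin$ be the local smooth solution of \eqref{sym} with these data. The method of characteristics gives a hypersurface $\Sigma_0=\{z=Z_0(t,y)\}$ that issues from $\Gamma$ and is acoustic for $\Uin$. The trace $G=\Uin|_{\Sigma_0}$ satisfies \eqref{constraint}, and $\p_tZ_0(0,\cdot)=\lambda_0:=u_0\cdot n+c_0$. Put
\[
\zeta=z-Z_0(t,y),\qquad \sigma=\zeta/t,\qquad S=1+\max_\Gamma(r_0+c_0).
\]
The leading profile of the fan is
\begin{equation}\label{V0}
V_0(\sigma,y)=\big(r,\ u_0+(r_0-r)N\big),\qquad\text{where}\quad r+c(r)=r_0+c_0+\sigma ,
\end{equation}
and the data are evaluated at $y$. It is defined for all $\sigma\in\R$ and satisfies
\[
\p_\sigma V_0=\frac{(1,n)}{1+c'},\qquad w+c=\lambda_0+\sigma,\qquad V_0(\sigma_*,y)=(0,u_*).
\]
Its components $R_-$ and $v$ do not depend on $\sigma$.

\subsection{Existence}

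\begin{prop}\label{fan}
There is $V\in C^\infty([0,T]\times[-S,1]\times\Gamma)$ with $V|_{t=0}=V_0$ and $V|_{\sigma=0}=G$, such that $U=V(t,\sigma,y)$ solves $P(U)=0$ for $0<t\le T$ and $-S\le\sigma\le0$.
\end{prop}

\begin{proof}
\emph{Step 1: The expansion at $t=0$.} With $\p_t$ taken at fixed $\sigma$, and the coefficients evaluated at $\zeta=t\sigma$, the equation is
\begin{equation}\label{blow}
tP(U)=t\TT(V)V+(B(V)-\sigma)\p_\sigma V=0 .
\end{equation}
We look for a formal series $V\sim\sum_kt^kV_k(\sigma,y)$ whose value at $\sigma=0$ is the Taylor series of $G$. At $t=0$ we have $B(V)=A(V,n)-\lambda_0$. In the variables $(R_+,R_-,v)$ the matrix $A(V,n)$ is diagonal, with entries $w+c$, $w-c$ and $w$. Hence $V_0$ solves \eqref{blow} at order zero. At order $k\ge1$ the components of $V_k$ must satisfy
\begin{equation}\label{rec}
kR_{-,k}-2c\,\p_\sigma R_{-,k}=f_1,\qquad kv_k-c\,\p_\sigma v_k=f_2,\qquad (k+1)R_{+,k}+\frac{c'-1}{c'+1}R_{-,k}=f_3 .
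\end{equation}
Here $c,c'$ are evaluated on $V_0$, and the $f_i$ are determined by $V_0,\dots,V_{k-1}$. We solve the first two equations with the values at $\sigma=0$ prescribed by $G$. The third determines $R_{+,k}$.

We must check that $R_{+,k}$ also has the right value at $\sigma=0$. By induction, $V|_{\sigma=0}=G+\beta(y)t^ke+O(t^{k+1})$ for some $\beta$. Take the scalar product of \eqref{blow} at $\sigma=0$ with $e$. By \eqref{constraint}, the first term gives $k\beta t^k+O(t^{k+1})$. Since $B(G)e=0$, the second gives
\[
e\cdot(B(V)-B(G))\p_\sigma V=\beta t^k\,\p_\sigma(w+c)|_{V_0}+O(t^{k+1})=\beta t^k+O(t^{k+1}).
\]
Here we used that $\p_\sigma V_0$ is parallel to $e$ at $t=0$. Thus $(k+1)\beta=0$, as required.

By Borel's lemma there is a smooth $V^\flat$ on $[0,T]\times[-S-2,2]\times\Gamma$ with this expansion. After adding a flat function of $(t,y)$ we have $V^\flat|_{\sigma=0}=G$. Let $U^\flat$ be the corresponding function of $(t,x)$. Then $P(U^\flat)$ is flat at $t=0$.

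\emph{Step 2: The expansion at $\Sigma_0$.} The functions $t^kU^\flat_{[k]}$ are smooth on $[0,T]\times\Gamma$, and $F_k=\p_\zeta^kP(U^\flat)|_{\Sigma_0}$ is flat at $t=0$. We solve \eqref{hier2} in the form $U_{[k]}=U^\flat_{[k]}+W_k$, with $W_0=0$ and $W_k$ flat at $t=0$. By \eqref{hier}, the equations are
\[
BW_{k+1}+\TT W_k+\Phi_k-\Phi_k^\flat=-F_k,\qquad k\ge0,
\]
and $e\cdot F_0=0$ by \eqref{constraint}. Suppose that the $W_j$ with $j<k$ have been found. The equation of index $k-1$ determines $W_k^\perp$, which is flat. By the structure of $\Phi_k$, and since $tU_{[1]}^\flat$ is smooth, the $e$-component of the equation of index $k$ has the form
\[
tX\beta+b\beta+q\beta^2=f,\qquad \beta=e\cdot W_k .
\]
Here $b,q$ are smooth, $f$ is flat, and $q=0$ for $k\ge2$. Lemma \ref{fuchs}(1) gives all the $W_k$ on a common time interval. Add to $U^\flat$ a Borel sum in $\zeta$ of the $W_k$. We obtain a smooth function $V^a(t,\sigma,y)$ with the same expansion at $t=0$ and the same trace $G$, whose error is flat both at $t=0$ and at $\sigma=0$.

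\emph{Step 3: The exact solution.} Let $U^a=\chi_0(\sigma)V^a$, extended by zero to $\R^d$, where $\chi_0\in C_c^\infty((-S-2,2))$ equals $1$ on $[-S-1,1]$. Let $\chi_1$ be smooth, with $\chi_1=0$ for $\sigma\le-S-1$ and $\chi_1=1$ for $\sigma\ge-S$. By Step 2, the function
\[
F=\chi_1(\sigma)1_{\{\sigma\le0\}}P(U^a)
\]
is smooth in $(t,x)$ and flat at $t=0$. Let $W$ be given by Lemma \ref{fuchs}(2). Then $U=U^a+W$ is smooth in $(t,\sigma,y)$ and solves $P(U)=0$ for $-S\le\sigma\le0$.

Ahead of $\Sigma_0$ we have $P(U)=P(U^a)$, and $\Sigma_0$ is acoustic for $U^a$. Lemma \ref{energy}(1), with $\chi=1$ and $\ell\le C/t$, gives $E(t)\le(t/\eps)^CE(\eps)$. The right side tends to zero as $\eps\to0$. Hence $W=0$ ahead of $\Sigma_0$, and $U|_{\Sigma_0}=G$.
\end{proof}

Since $\nabla\sigma=n/t+O(1)$, the fan satisfies
\begin{equation}\label{grad}
\nabla r=\frac{n}{(1+c')t}+O(1),\qquad \nabla u=\frac{n\otimes n}{(1+c')t}+O(1).
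\end{equation}
For small $T$ it follows that $\p_zr>0$, $\nabla u+\nabla u^T\ge-CI$ and $D_tr<0$. So (R3) holds in the part of the fan where $r>0$.

\subsection{The effective Taylor coefficient}

Let $L=D_t+c\,\p_z$. In the fan, $L\sigma=(L\zeta-\sigma)/t$, and the numerator vanishes at $t=0$. So $L$ is a smooth vector field in the variables $(t,\sigma,y)$, and $a:=Lr$ is a smooth function of them. By \eqref{grad},
\begin{equation}\label{aabs}
D_tr+c|\nabla r|=a+O(t).
\end{equation}
Suppose that $\Sigma=\{\sigma=\varphi(t,y)\}$ is acoustic for the fan, with $\varphi$ smooth. Its defining function $\zeta'=t(\sigma-\varphi)$ has $\p_z\zeta'=1$ and $|\nabla\zeta'|=1+O(t^2)$. By \eqref{eik}, $L\zeta'=O(t^2)$ on $\Sigma$, so $L(\sigma-\varphi)=O(t)$ there. Therefore
\begin{equation}\label{trace}
Lr=(\p_t+v\cdot\nabla_\Gamma)(r|_\Sigma)\qquad\text{on }\Sigma\text{ at }t=0 .
\end{equation}
The same formula holds for any $U$ that is smooth in $(t,x)$ and has the same trace on $\Sigma$. Thus the limit of $Lr$ at the corner depends only on this trace.

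\begin{lem}\label{acomp}
We have $a(0,\sigma_*(y),y)=\ta(y)$ for all $y\in\Gamma$.
\end{lem}
\begin{proof}
Put $m=\dive u-n\cdot\p_zu$ and $\kappa=v\cdot((v\cdot\nabla)n)$. Then \eqref{sym} gives $D_tr=-c\,\p_zw-cm$ and $D_tw=-c\,\p_zr+\kappa$. Hence
\begin{equation}\label{riem}
LR_+=-cm+\kappa,\qquad (L-2c\,\p_z)R_-=-cm-\kappa .
\end{equation}
The first equation shows that $LR_-=2a+cm-\kappa$.

We now set $t=0$, fix $y$, and use $r$ in place of $\sigma$ as the variable, so that $\p_r=(1+c')\p_\sigma$. By \eqref{V0}, $\kappa$ is independent of $r$, and
\[
m=\dive_\Gamma u_0+(r_0-r)\mc .
\]
Since $R_-=R_{-,0}(y)+tR_{-,1}(\sigma,y)+O(t^2)$, at $t=0$ we have $LR_-=R_{-,1}+v\cdot\nabla_\Gamma R_{-,0}$, and so
\[
\p_zR_-=\p_\sigma R_{-,1}=\p_\sigma(LR_-).
\]
The second equation in \eqref{riem} becomes $a+cm=c\,\p_\sigma(2a+cm)$. As $\p_rm=-\mc$, this is
\[
2\p_ra=\frac{1+c'}{c}\,a+m+c\mc .
\]
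Because $d\rho/dr=\rho/c$, we have $\mu'/\mu=-(1+c')/(2c)$. Thus $\p_r(\mu a)=\frac12\mu(m+c\mc)$ for $0\le r\le r_0$. By \eqref{trace} on $\Sigma_0$, the value of $a$ at $r=r_0$ can be computed from $\Uin$, and it equals $-c_0\dive u_0-\p_Nh_0$. Integrating from $0$ to $r_0$ and using $\mu(0)=1$ gives \eqref{adef}.
\end{proof}

\section{Construction of the solution when $\ta>0$}\label{secplus}

In this section $\ta>0$ on the component $\Gamma$.

\subsection{The rear edge of the fan}

\begin{lem}\label{rear}
There is $\varphi\in C^\infty([0,T]\times\Gamma)$ with $\varphi(0,\cdot)=\sigma_*$ and $-S<\varphi\le0$, such that $\Sigma_1=\{\sigma=\varphi\}$ is acoustic for the fan. The trace $G_1(t,y)=V(t,\varphi(t,y),y)$ satisfies \eqref{constraint} and $G_1(0,\cdot)=(0,u_*)$. Moreover $r=t\ta+O(t^2)$ on $\Sigma_1$.
\end{lem}
\begin{proof}
Write \eqref{eik} as $\p_tZ=\Lambda(U,Z,y,\nabla_\Gamma Z)$. For $Z_1=Z_0+t\varphi$ it becomes
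\[
t\p_t\varphi=\Lambda\big(V(t,\varphi,y),\,Z_0+t\varphi,\,y,\,\nabla_\Gamma Z_0+t\nabla_\Gamma\varphi\big)-\p_tZ_0-\varphi .
\]
The right side is a smooth function of $(t,y,\varphi,\nabla_\Gamma\varphi)$. It vanishes at $t=0$, because $w+c=\lambda_0+\sigma$ on $V_0$. After division by $t$ we therefore have a regular first order equation, which we solve by characteristics with $\varphi(0,\cdot)=\sigma_*\in(-S,0]$.

The right side also vanishes when $(\varphi,\nabla_\Gamma\varphi)=0$, because $\Sigma_0$ is acoustic. Hence $\varphi$ solves a homogeneous linear transport equation with smooth coefficients, and $\varphi\le0$ persists. So $\Sigma_1$ lies in the region where $P(U)=0$, which gives \eqref{constraint}. The last claim follows from \eqref{trace} and Lemma \ref{acomp}, since $r|_{\Sigma_1}$ vanishes identically at $t=0$.
\end{proof}

\subsection{Compatible data with the same trace}

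\begin{prop}\label{shadow}
For small $T$ there is $U^\sharp\in C^\infty([0,T]\times\R^d)$ such that $P(U^\sharp)=0$ ahead of $\Sigma_1$ and $U^\sharp|_{\Sigma_1}=G_1$. Its initial value satisfies all the conditions \eqref{comp}, and $-\p_Nh^\sharp(0)=\ta$ on $\Gamma$.
\end{prop}
\begin{proof}
We apply Section \ref{secjets} to $\Sigma_1$ and $G_1$, now with $\zeta=z-Z_1$. The initial values $\alpha_k(0,\cdot)$ are at our disposal. The field $D_t$ is the sum of $(D_t\zeta)\p_\zeta$ and a field tangent to the level sets of $\zeta$, and $D_t\zeta=-\bar c$ on $\{0\}\times\Gamma$. Together with the first equation of \eqref{hier2}, this gives
\[
D_t^kr=2^{-1/2}(-\bar c)^k\alpha_k+\big(\text{terms determined by }U_{[0]},\dots,U_{[k-1]}\big)\qquad\text{on }\{0\}\times\Gamma .
\]
Choose $\alpha_k(0,\cdot)$ inductively so that this vanishes, and solve \eqref{hier2}. All the $U_{[k]}$ are then smooth on a common interval $[0,T_0]$. Borel's lemma gives $U^b\in C_c^\infty([0,T_0]\times\R^d)$ with these transversal derivatives. It satisfies \eqref{comp}, and $P(U^b)$ is flat on $\Sigma_1$.

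Now solve backward in time the problem
\[
P(U^\sharp)=1_{\{\text{behind }\Sigma_1\}}P(U^b),\qquad U^\sharp(T)=U^b(T).
\]
The source is smooth, and the Sobolev norms of the source and of the data are bounded independently of $T\le T_0$. So for small $T$ there is a smooth solution on all of $[0,T]$. By Lemma \ref{energy}(2), $U^\sharp=U^b$ behind $\Sigma_1$. The two functions therefore agree to infinite order on $\Sigma_1$.

Since $P(U^\sharp)=0$ ahead of $\Sigma_1$, the time derivatives of $U^\sharp$ at the corner are those computed from its initial value by \eqref{sym}. This proves \eqref{comp}. Finally, $D_tr^\sharp=0$ at the corner, so there $\p_zh^\sharp=Lr^\sharp=\ta$ by \eqref{trace} and Lemma \ref{rear}.
\end{proof}

\subsection{The region behind the fan}

We first remove the topological restriction in Theorem \ref{lind}.

\begin{lem}\label{collar}
For small $\delta$ and $T$, there is a smooth solution $U^\ast$ of \eqref{euler} on a region $\{Z_2(t,y)\le z\le\delta\}$ that has initial value $U^\sharp(0)$ and satisfies \eqref{bc} on $z=Z_2$. Here $Z_2$ is smooth and $Z_2(0,\cdot)=0$.
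\end{lem}
\begin{proof}
Fix $y_0\in\Gamma$. Choose a domain $\Omega'$ that coincides with $\Omega$ near $y_0$ and whose closure is diffeomorphic to a closed ball. Using a cutoff and a defining function of $\Omega'$, choose smooth data on $\overline{\Omega'}$ that equal $U^\sharp(0)$ near $y_0$ and satisfy $r>0$ in $\Omega'$, $r=0$ on $\p\Omega'$, and \eqref{taylor}.

Let $z',n'$ be the distance and the inward normal for $\Omega'$, and let $k\ge1$. Add to the data the term $(z')^k\beta_k/k!$ times $(1,0)$ if $k$ is even, or times $(0,n')$ if $k$ is odd. By \eqref{sym}, this leaves $D_t^jr|_{\p\Omega'}$ unchanged for $j<k$ and changes $D_t^kr|_{\p\Omega'}$ by $(-\bar c)^k\beta_k$. We can thus choose $\beta_k\in C^\infty(\p\Omega')$ successively so that \eqref{comp} holds. All the $\beta_k$ vanish on a fixed neighborhood of $y_0$, where the data were already compatible. The correction to $r$ is $O((z')^2)$, so a Borel sum with sufficiently thin support preserves $r>0$ and \eqref{taylor}. Theorem \ref{lind} applies to the corrected data.

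Cover $\Gamma$ by finitely many balls, such that on the double of each ball the domain and data of one such problem agree with $\Omega$ and $U^\sharp(0)$. By Lemma \ref{extend} and Proposition \ref{unique}, for a short time the corresponding solutions agree on the intersections of the balls. So do their fluid domains, which are the supports of the densities. They patch together to give $U^\ast$.
\end{proof}

At $t=0$ we have $\p_tZ_2=u_*\cdot n$ and $\p_tZ_1=u_*\cdot n+\bar c$. Hence $Z_2<Z_1$ for small $t>0$. Apply Lemma \ref{energy}(1) to $U^\sharp$ and $U^\ast$, with $\chi=(\delta-z-Mt)_+$ and $M$ large. It shows that $U^\ast=U^\sharp$ just ahead of $\Sigma_1$, and so $U^\ast|_{\Sigma_1}=G_1$. Define
\begin{equation}\label{glue}
U=\begin{cases}\Uin,& z\ge Z_0,\\ V(t,\sigma,y),&Z_1\le z\le Z_0,\\ U^\ast,&Z_2\le z\le Z_1 .\end{cases}
\end{equation}

\begin{prop}\label{plus}
For small $T$, the function \eqref{glue} has the properties listed in part A of Theorem \ref{main}. Near $\Gamma$ it extends to a triple that satisfies (R1)--(R4).
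\end{prop}
\begin{proof}
The traces agree on $\Sigma_0$ and $\Sigma_1$, including at points where these surfaces touch. So $U$ is locally Lipschitz for $t>0$ and solves \eqref{sym} a.e. Its first derivatives are bounded except in the fan, where they are $O(1/t)$ on a set of measure $O(t)$. Lemma \ref{extend}, applied to $U^\ast$, provides the extension to the vacuum and the required properties for $z\le Z_1$.

By Lemma \ref{rear} and \eqref{grad}, there is $\gamma_1>0$ such that $r\ge\gamma_1t$ on $\{Z_1\le z\le Z_0\}$. We have seen that (R3) holds there.

It remains to treat $z\ge Z_0$. Use the coordinates $(t,z-Z_0,y)$. If $r_0(y_0)=0$ with $y_0\in\Gamma$, the bound on $\Sigma_0$ gives $\p_tr\ge\gamma_1$ at $(0,0,y_0)$. Since $r\ge0$ initially, we get $r\ge\gamma_1t/2$ near this point. Near every other point of $\{0\}\times\overline\Omega$ in the collar, $r$ has a positive lower bound. By compactness $h\ge t/C$ in the part of the collar ahead of $\Sigma_0$.

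Follow a particle backward from a point of this region. It stays ahead of $\Sigma_0$, because $D_t(z-Z_0)<0$ on $\Sigma_0$, and so it starts with $h\ge0$. Taylor's formula along its path gives $0\le h-tD_th+Ct^2$. Therefore
\[
D_th\le h/t+Ct\le(t^{-1}+C)h,
\]
which completes the proof of (R3).
\end{proof}

\section{Construction of the solution when $\ta<0$}\label{secminus}

In this section $\ta<0$ on the component $\Gamma$. Let $U=(r,u)$ be equal to $\Uin$ for $\sigma\ge0$ and to the fan for $-S\le\sigma\le0$. It is locally Lipschitz for $t>0$.

\begin{prop}\label{minus}
Near $\Gamma$ there is a triple that satisfies (R1)--(R4), takes the given initial data, agrees with $U$ where $\hh>0$, and has the form B of Theorem \ref{main}.
\end{prop}

\begin{proof}
\emph{Step 1: The set of zero pressure.} Let $\Psi_t(\omega)=\omega+tu_*(\omega)$ for $\omega$ near $\Gamma$. The surface $\Psi_t(\Gamma)$ is a smooth graph $z=Z_2(t,y)$. On it $\sigma=\sigma_*-\bar c+O(t)>-S$, so $r<0$ there. Put
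\[
f(t,\omega)=r(t,\Psi_t(\omega)),\qquad 0<t\le T,\quad 0\le z(\omega)\le\delta .
\]
We claim that there is $\eps>0$ with the following property, for all small $\delta$ and $T$. Wherever $|f|\le\eps$, each smooth piece of $U$ present at $(t,\Psi_t(\omega))$ satisfies
\begin{equation}\label{space}
D_tr+c|\nabla r|\le-\eps,\qquad |u-u_*(\omega)|\le c/2 .
\end{equation}
In the fan, $|r|\le\eps$ forces $|\sigma-\sigma_*|\le C(\eps+T)$, and the claim follows from \eqref{aabs} and Lemma \ref{acomp}. In the piece $\Uin$, as $\eps,\delta,T\to0$ the points in question can accumulate only at points $(0,y_0)$ with $y_0\in\Gamma$ and $r_0(y_0)=0$. There $u_0=u_*$, and $|\nabla r_0|=\p_zr_0$ because $r_0\ge0$ on $\overline\Omega$. So $D_tr+c|\nabla r|=\ta(y_0)$ at such a point, and the claim follows by continuity.

From now on the constants are independent of $\delta$ and $T$. By \eqref{space},
\[
\p_tf=D_tr+(u_*-u)\cdot\nabla r\le-\eps-C^{-1}|\nabla_\omega f|\qquad\text{a.e.\ on }\{|f|<\eps\}.
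\]
If $z(\omega)>0$, then $f(0+,\omega)=r_0(\omega)>0$. Hence $f(\cdot,\omega)$ has at most one zero, after which it is negative. Let $\theta(\omega)$ be this zero, or $T$ if there is none. The last inequality shows that $\theta$ is Lipschitz with constant $C$. Since $f<0$ on $(0,T]\times\Gamma$, we have $\theta\to0$ at $\Gamma$, and we set $\theta=0$ for $z(\omega)\le0$. Given $\delta$, we take $T$ so small that $\theta=T$ for $z(\omega)\ge\delta/2$.

\emph{Step 2: The free motion.} By \eqref{V0}, in the fan $u-rn$ is the sum of $u_*$ and $t$ times a smooth function of $(t,\sigma,y)$. So $u-rn$ is Lipschitz in $(t,x)$, uniformly up to $t=0$, and it equals $u_*$ on $\{0\}\times\Gamma$. Fix $K$ with $\dive_\Gamma u_*+K\ge1$, and define for $|z(\omega)|\le\delta$
\[
g(\omega)=\begin{cases}(u-rn)\big(\theta(\omega),\Psi_{\theta(\omega)}(\omega)\big)-u_*(\omega),&z(\omega)>0,\\ Kz(\omega)\,n(\omega),&z(\omega)\le0,\end{cases}
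\qquad Y_t(\omega)=\Psi_t(\omega)+(t-\theta(\omega))_+\,g(\omega).
\]
The function $g$ is Lipschitz with constant $C$ and vanishes on $\Gamma$. Hence $Y_t-\mathrm{Id}$ has Lipschitz constant at most $C(\delta+T)$, which we make small. Then $Y_t$ is bi-Lipschitz, and it agrees with $\Psi_t$ on $\Gamma$ and on $\{\theta\ge t\}$. Let $O_t=\{z(\omega)>0,\ \theta(\omega)<t\}$. The map $\Psi_t^{-1}Y_t|_{O_t}$, extended by the identity, is the identity plus a contraction of $\R^d$, and so it is a bijection. Thus $Y_t(O_t)=\Psi_t(O_t)$. This set is the open layer between $z=Z_2$ and the zero set of $r$.

Let $\ut=u$ where $f\ge0$, and
\[
\ut(t,Y_t(\omega))=u_*(\omega)+g(\omega)\qquad\text{for }t>\theta(\omega).
\]
The two definitions match on $\{r=0\}$. In the layer and beyond it, $\ut$ is Lipschitz with constant $C$ and $\Dt\ut=0$.

\emph{Step 3: The free motion is expansive.} For a.e.\ $\omega\in O_T$ we may differentiate in $\omega$ the identities
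\[
r(\theta,\Psi_\theta(\omega))=0,\qquad u(\theta,\Psi_\theta(\omega))=u_*+g,
\]
using one of the two smooth pieces of $U$. This is legitimate at the density points of the set of $\omega$ belonging to that piece. Consider the limit as $t\downarrow\theta(\omega)$ of the space-time differential $d\ut$ along the line $Y_t(\omega)$. It agrees with $du$ on the tangent space of $\{r=0\}$, so $d\ut=du+\beta\,dr$ for a vector $\beta$. Evaluating on $D_t$ gives $0=-c\nabla r+\beta D_tr$. By \eqref{sym} and \eqref{space}, at the initial point of the line
\[
\dive\ut=\dive u+\beta\cdot\nabla r=\frac{|D_tr|^2-c^2|\nabla r|^2}{c\,|D_tr|}\ge\frac{|D_tr|-c|\nabla r|}{c}\ge\frac{\eps}{\bar c}.
\]
For $z(\omega)<0$, the initial divergence is at least $1-C\delta$. Along a.e.\ line the matrix $\nabla\ut$ is bounded and solves $\Dt\nabla\ut=-(\nabla\ut)^2$. So for small $\delta$ and $T$ we have $\dive\ut>0$ a.e.\ in the layer and beyond it.

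\emph{Step 4: The reference solution.} Where $f>0$, let $(\rt,\hh)$ be the density and enthalpy of $U$. At the point $Y_t(\omega)$ with $t\ge\theta(\omega)$, set
\[
(\rt,\hh)=\Big(\exp\Big(-\int_{\theta(\omega)}^t\dive\ut(\tau,Y_\tau(\omega))\,d\tau\Big),\,0\Big)\ \text{ if }z(\omega)>0,\qquad (\rt,\hh)=\big(0,-z(\omega)^2\big)\ \text{ if }z(\omega)\le0 .
\]
Then $0<\rt<1$ a.e.\ in the layer. Along a.e.\ flow line of the locally Lipschitz field $\ut$, the function $\rt$ is absolutely continuous and solves $\Dt\rt=-\rt\dive\ut$. This gives (R2). Condition (R1) holds as in Proposition \ref{plus}, and the data are attained because $\theta>0$ in $\Omega$.

On $\{\hh\le0\}$ we have $\Dt\ut=0$, $\Dt\hh=0$, $|\nabla\hh|^2\le C|\hh|$ and $\dive\ut>0$, which is (R4). Finally, (R3) holds in the fan by \eqref{grad}. In the piece $\Uin$, either $r\le\eps$, and then $D_tr<0$ by \eqref{space}, or $\hh$ is bounded below. So (R3) holds there too.
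\end{proof}

\section{Existence and uniqueness for the liquid problem}

\begin{proof}[Proof of Theorem \ref{main}]
The function $\ta$ has a fixed sign on each of the finitely many components of $\Gamma$. Apply Proposition \ref{plus} or Proposition \ref{minus} in disjoint collars of the components. Near the inner edge of each collar the result equals $\Uin$, and we use $\Uin$ in the rest of the liquid. There $h$ has a positive lower bound for small $T$. Near the outer edge of each collar $\hh$ has a negative upper bound, and we interpolate to $(\hh,\ut)=(-1,0)$ as in Lemma \ref{extend}.

This gives a reference solution on $[0,T]\times\R^d$ with the prescribed data. It is admissible, satisfies \eqref{weak} with equality, and has the stated form. Uniqueness follows from Proposition \ref{unique} by letting $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\pm\ta(y_0)>0$. Choose a smooth function $\psi\ge0$ on $\Gamma$ that vanishes near $y_0$ and equals $1$ wherever $\pm\ta\le0$. Replace $u_0$ by $u_0\mp K\psi(y)z\chi(z)n$, where $\chi$ is a cutoff equal to $1$ near zero. This does not change $u_0|_\Gamma$, and it changes $\dive u_0|_\Gamma$ by $\mp K\psi$. By \eqref{adef}, the new coefficient is $\ta\pm K\psi c_0\mu(r_0)$. For large $K$ it has the sign of $\ta(y_0)$ on all of $\Gamma$.

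The proof of Theorem \ref{main} gives a reference solution for the new data. By Proposition \ref{unique}, every admissible solution for the original data agrees with it near $(0,y_0)$. If $\ta(y_0)<0$, the set $\{0<\rho<1\}$ therefore has positive measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ray}]
For these data, \eqref{adef} reduces to
\[
\ta=-\frac{\mc}{2}\int_0^{r_0}\mu(r)\big(r_0-r+c(r)\big)\,dr ,
\]
and the integral is a positive constant. For the exterior of a strictly mean convex cavity, $N$ points into the cavity and $\mc<0$, so Theorem \ref{main} applies with $\ta>0$. If $\Omega$ is bounded, then $\mc>0$ at a point of $\Gamma$ farthest from the origin, and Theorem \ref{local} applies.
\end{proof}

\end{document}
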